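\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\oH}{\mathring H}
\newcommand{\eps}{\epsilon}
\newcommand{\beff}{\beta_{\rm eff}}

\title{Screening of supercritical charges in the Hartree theory of graphene}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the response of the Dirac sea of undoped graphene to an out-of-plane point charge, or to an axially symmetric distribution of charges, in Hartree theory without an ultraviolet cutoff. For every external charge and every strength of the interaction, we prove that the charge seen from large distances does not exceed the critical value $1/2$ of the Dirac-Coulomb problem. At weak coupling we derive the renormalization group equation of Shytov, Katsnelson and Levitov, uniformly out to infinite distance. This shows that the bound is sharp and that screening stops at the critical charge. The main tool is a new virial inequality for the polarization density of a radial Dirac operator.
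\end{abstract}

\section{Introduction}

Near the neutrality point, the charge carriers in graphene obey the massless Dirac equation in two space dimensions \cite{CN}. Their kinetic energy scales like the Coulomb energy. The strength of an external charge $Ze$ is therefore measured at all distances by one number, $\beta=Z\alpha$. Here $\alpha=e^2/(\eps_d\hbar v_F)$, where $v_F$ is the Fermi velocity and $\eps_d$ is the dielectric constant of the surroundings. When $|\beta|>1/2$, particles of lowest angular momentum in the potential $-\beta/|x|$ fall to the center, and the charge is called \emph{supercritical}. Since $\alpha$ is of order one, small clusters of ions reach this regime, and the resulting resonances have been observed \cite{Wang}.

How much of such a charge is visible from far away once the carriers have rearranged themselves? The available theories disagree. Linear response theory divides the charge by a dielectric constant \cite{Shung}, so that a large charge stays supercritical. The Thomas-Fermi theory of DiVincenzo and Mele \cite{DM} and Katsnelson \cite{Kat} predicts complete screening, with a density tail $1/(r\ln r)^2$. Moroz and Muratov \cite{MM} proved this for the Thomas-Fermi functional. Lu, Moroz and Muratov \cite{LMM}, whose paper is our starting point, added a nonlocal von Weizs\"acker term. They proved that there is no response below a threshold value of $Z$. Above it, their formal asymptotics and numerics indicated that the induced charge exceeds the external one.

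Another answer was proposed by Shytov, Katsnelson and Levitov \cite{SKL}; see also \cite{PNC,FNS}. They computed the polarization of the Dirac sea in a pure Coulomb field. Assuming that the effective charge varies slowly with $\ln r$, they turned this into a renormalization group equation, according to which the sea screens the excess over $1/2$ and nothing more. Terekhov, Milstein, Kotov and Sushkov \cite{TMKS} treated subcritical charges self-consistently, Nishida \cite{Nis} found log-periodic terms in the supercritical polarization, and Aharony et al.\ \cite{ACKMR} placed the problem in the theory of conformal line defects. These works are not mathematically rigorous, and the slow variation assumed in \cite{SKL} has no small parameter behind it at strong coupling. On the mathematical side, Hainzl, Lewin and Sparber \cite{HLSp} constructed Hartree-Fock ground states of graphene with a defect and an ultraviolet cutoff, and studied their linear response. We know of no rigorous result on the far field of a large charge in a self-consistent quantum model of graphene.

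We address the question in the Hartree theory of the Dirac sea. This is the theory that linear response, Thomas-Fermi theory and the equation of \cite{SKL} all approximate. In dimensionless form its energy is
\begin{equation}\label{E0}
E(Q)=\Tr(DQ)-\int_{\RR^2}V\rho_Q\,d^2x+\frac g2\iint_{\RR^2\times\RR^2}\frac{\rho_Q(x)\rho_Q(x')}{|x-x'|}\,d^2x\,d^2x'.
\end{equation}
Here $D$ is the massless Dirac operator, $Q$ is the deviation of the density matrix from the free sea, $\rho_Q$ is its density, and $g=4\alpha$. For a point charge, $V(x)=\beta(1+|x|^2)^{-1/2}$.

We first show that \eqref{E0} has a ground state without any cutoff (Theorem \ref{t:ex}). Our main result, Theorem \ref{t:main}, states that for \emph{all} $\beta$ and $g>0$ the total potential is asymptotically Coulombic on every large scale, with effective charge at most $1/2$ in absolute value. Theorem \ref{t:rg} justifies the equation of \cite{SKL} as $g\to0$, and shows that $1/2$ cannot be lowered.

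The difficulty is that the density depends nonlocally on the potential, and neither a maximum principle nor a spectral gap is available. We use instead that the energy gained by the sea in a radial potential decreases when the potential is compressed by the maps $1/r\mapsto1/r+\tau$. The infinitesimal form of this fact is the virial inequality of Theorem \ref{t:vir}. Its weight recalls the multiplication by $|x|$ in the ionization bounds of Benguria and Lieb \cite{Lieb}. Its proof combines Krein's continuous orthogonal polynomials \cite{Den} with the passivity of thermal states \cite{PW}. The idea of comparing a state with the vacuum on a light cone comes from the entropic proof of the $g$-theorem by Casini, Salazar Landea and Torroba \cite{CST}; see also \cite{CKR}. We do not use any result of these papers.

In Sec.~\ref{s:model} we describe the model, and in Sec.~\ref{s:res} we state the results. Sec.~\ref{s:pre} collects estimates for the half-Laplacian and for radial Dirac operators. Sec.~\ref{s:var} sets up the variational problem and proves Theorem \ref{t:ex}. Theorem \ref{t:vir} is proved in Sec.~\ref{s:vir}, and Theorems \ref{t:main} and \ref{t:rg} in Sec.~\ref{s:main}.

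\section{Model}\label{s:model}

Let $D=-i\sigma_1\partial_1-i\sigma_2\partial_2$ on $L^2(\RR^2;\mathbb C^2)$, where $\sigma_1,\sigma_2$ are Pauli matrices, and let $P_\pm=\mathbf 1(\pm D>0)$. Each of the four spin and valley species is described by a density matrix $0\le\gamma\le1$. By convexity we may take the same $\gamma$ for all four. We write $Q=\gamma-P_-$ and place a charge $Ze$ at distance $d$ from the layer. Measuring lengths in units of $d$ and the Hartree energy in units of $4\hbar v_F/d$ gives \eqref{E0}, with $\beta=Z\alpha$ and $g=4\alpha$.

This is the two-dimensional massless version of the reduced Bogoliubov-Dirac-Fock model \cite{CI,HLSe}. It omits exchange, and hence the renormalization of the Fermi velocity. Formally it is the limit of the many-body problem for a large number of species at fixed $g$.

We give a meaning to \eqref{E0} as in \cite{HLSe,HLSp}. Put $Q_{\pm\pm}=P_\pm QP_\pm$. The constraint $-P_-\le Q\le P_+$ is equivalent to $Q^2\le Q_{++}-Q_{--}$. The kinetic energy and the set of states are
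\[
T(Q)=\Tr|D|^{1/2}(Q_{++}-Q_{--})|D|^{1/2},\qquad
\mathcal K=\{Q:\ -P_-\le Q\le P_+,\ T(Q)<\infty\}.
\]
In particular, $\|Q|D|^{1/2}\|_{HS}^2\le T(Q)$ in the Hilbert-Schmidt norm.

Let $\Lambda=|\nabla|$ be the half-Laplacian, and let $\|\cdot\|_{\pm1/2}$ be the norms of the homogeneous Sobolev spaces $\oH^{\pm1/2}(\RR^2)$. All potentials are real. For $f\in\mathcal X:=\oH^{1/2}\cap L^3$ we define
\begin{equation}\label{rho}
\langle\rho_Q,f\rangle=\int_{\RR^2}f\,(\rho_{Q_{++}}+\rho_{Q_{--}})\,d^2x
+2\Re\Tr\big[(|D|^{-1/2}P_+fP_-)(Q|D|^{1/2})\big].
\end{equation}
The relativistic Lieb-Thirring inequality \cite[Ch.~4]{LS} gives $\int|\rho_{Q_{\pm\pm}}|^{3/2}\le CT(Q)$. Also $\||D|^{-1/2}P_+fP_-\|_{HS}=C\|f\|_{1/2}$, because the integral $\int|p|^{-1}(1-\cos\angle(p,p+k))\,d^2p$ converges and is homogeneous of degree one in $k$. Hence, as in \cite{HLSp},
\begin{equation}\label{rhobd}
|\langle\rho_Q,f\rangle|\le C\big(T(Q)^{2/3}\|f\|_{L^3}+T(Q)^{1/2}\|f\|_{1/2}\big).
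\end{equation}

\section{Statement of results}\label{s:res}

For $g>0$ and $V\in\oH^{1/2}$ we minimize
\[
E(Q)=T(Q)-\langle\rho_Q,V\rangle+\pi g\|\rho_Q\|_{-1/2}^2
\quad\text{over}\quad
\mathcal A=\{Q\in\mathcal K:\ \rho_Q\in\oH^{-1/2}\}.
\]

\begin{theorem}\label{t:ex}
The energy $E$ has a minimizer over $\mathcal A$, and all minimizers have the same density $\rho$. With the total potential $\phi=V-2\pi g\Lambda^{-1}\rho\in\oH^{1/2}$, every minimizer satisfies
\begin{equation}\label{EL}
\mathbf 1(D-\phi<0)\le P_-+Q\le\mathbf 1(D-\phi\le0).
\end{equation}
\end{theorem}

For the results on screening we assume in addition that
\begin{equation}\label{V}
V\text{ is radial},\qquad \Lambda V\in C^1,\qquad |\Lambda V|+|x\cdot\nabla\Lambda V|\le C(1+|x|)^{-3}.
\end{equation}
The external charge is $\beta=\frac1{2\pi}\int\Lambda V\,d^2x$. For the point charge, $\Lambda V=\beta(1+|x|^2)^{-3/2}$. More generally, \eqref{V} holds for every axially symmetric finite signed measure with compact support off the layer. By uniqueness $\phi$ is radial, and we define the effective charge at distance $R$ by
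\[
\beff(R)=R\,\phi(R).
\]

\begin{theorem}\label{t:main}
Let $g>0$ and let $V$ satisfy \eqref{V}. Then $\phi$ is continuous away from the origin, and
\begin{equation}\label{half}
\limsup_{R\to\infty}|\beff(R)|\le\frac12 .
\end{equation}
Furthermore, as $R\to\infty$,
\begin{equation}\label{coul}
R\phi(Rx)-\frac{\beff(R)}{|x|}\to0,\qquad gR^2\rho(Rx)-\big(\beta-\beff(R)\big)\delta(x)\to0,
\end{equation}
locally uniformly in $\RR^2\setminus\{0\}$ and in $\mathcal D'(\RR^2)$, respectively.
\end{theorem}

In physical units, the number of induced electrons in a large disk with a smoothed edge differs from $Z$ by at most $1/(2\alpha)+o(1)$, however large $Z$ is. In particular, the prediction of linear response theory fails for large charges at every coupling strength.

Next we determine the effective charge at weak coupling. The equation of \cite[Eqs.~(3) and (29)]{SKL}, with both signs of the angular momentum counted, is
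\begin{equation}\label{RG}
\frac{dq}{ds}=-\frac1\pi\sum_{j\in\ZZ+\frac12}\Omega_j(q),\qquad q(0)=\beta,\qquad
\Omega_j(q)=\sgn(q)\sqrt{(q^2-j^2)_+}\,.
\end{equation}
Its right-hand side is continuous and nonincreasing, so it has a unique solution for $s\ge0$. This solution reaches the value $q_\infty=\sgn(\beta)\min\{|\beta|,\frac12\}$ at a finite time $s_*\ge0$ and stays there.

\begin{theorem}\label{t:rg}
Let $V$ satisfy \eqref{V}. Then for every $s_1>0$,
\[
\lim_{g\to0}\ \sup_{R\ge e^{s_1/g}}\big|\beff(R)-q(g\ln R)\big|=0 .
\]
In particular, $\liminf_{R\to\infty}\beff(R)$ and $\limsup_{R\to\infty}\beff(R)$ both tend to $q_\infty$ as $g\to0$.
\end{theorem}

Thus the constant in \eqref{half} is optimal, and for $\beta\ne0$ and small $g$ there is neither complete screening nor overscreening. For large $q$ the right-hand side of \eqref{RG} is close to $-q^2/2$, which gives the logarithmic Thomas-Fermi law of \cite{Kat}. That law therefore describes an intermediate range of distances. Beyond $R\approx e^{s_*/g}$ it is replaced by a Coulomb tail, as was argued in \cite{SKL,FNS}.

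Both theorems rest on an inequality for the non-interacting sea. Let $\mathcal C$ be the set of radial functions in $C_c^\infty(\RR^2\setminus\{0\})$. A rotation invariant $Q\in\mathcal K$ is a direct sum of blocks $Q_j\in\mathcal K$, indexed by the angular momentum $j\in\ZZ+\frac12$. We call $j$ a \emph{channel}, and write $\langle\rho_{Q_j},f\rangle=\int_0^\infty\rho_jf\,dr$ for $f\in\mathcal C$. A potential $\phi\in\mathcal C$ is \emph{resonant} in channel $j$ if the radial equation \eqref{sys} below has a nonzero bounded solution at $\omega=0$.

\begin{theorem}\label{t:vir}
Let $\phi\in\mathcal C$ be non-resonant in channel $j$, and let $Q\in\mathcal K$ be rotation invariant and satisfy \eqref{EL}. Then
\begin{equation}\label{vir}
-\int_0^\infty r^2\phi'(r)\rho_j(r)\,dr\ \ge\ \pi\int_0^\infty r\rho_j(r)^2\,dr .
\end{equation}
\end{theorem}

We leave two questions open. We do not prove that the slowly varying function $\beff(R)$ has a limit at fixed $g$, and we do not treat external charges without axial symmetry.

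\section{Preliminaries}\label{s:pre}

Throughout, $r=|x|=e^t$. A prime on a function denotes $\partial_r$, and a dot denotes $r\partial_r$. To a radial potential $\phi$ we associate the function $\nu(t)=r\phi(r)$. The letters $C$ and $c$ denote positive constants.

\subsection{Functional setting}

Recall that $\oH^{1/2}\subset L^4$ and $L^{4/3}\subset\oH^{-1/2}$. By H\"older's inequality, the radial part of $\oH^{1/2}$ embeds in $L^1((0,R),dr)$ for every $R$. The set $\mathcal C$ is dense in the radial part of $\mathcal X$, since cutting out a shrinking disk has vanishing cost in both norms. We set
\[
\|\nu\|_*=\sup_t\|\nu\|_{L^4(t,t+1)},\qquad
\mathcal I(\nu)=\iint_{|t-t'|<1}\frac{|\nu(t)-\nu(t')|^2}{|t-t'|^2}\,dt\,dt'.
\]

Fix a radial nonincreasing $\chi\in C_c^\infty(\RR^2)$ equal to one near the origin. The smoothed enclosed charge is
\[
\bar\nu(t)=\frac1{2\pi}\langle\phi,\chi(e^{-t}\cdot)\rangle_{1/2}=\int_0^\infty\nu(t+\ln r)\,\Lambda\chi(r)\,dr .
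\]
Here $|\Lambda\chi|\le C(1+r)^{-3}$ and $\int_0^\infty\Lambda\chi\,dr=\chi(0)=1$. The Sobolev-Poincar\'e inequality on overlapping unit intervals therefore gives
\begin{equation}\label{poin}
\sup_t\|\nu-\bar\nu(t)\|_{L^4(t,t+1)}\le C\,\mathcal I(\nu)^{1/2}.
\end{equation}

\begin{lemma}\label{l:mellin}
For all $\phi\in\mathcal C$ we have $-\langle\phi,r^2\phi'\rangle_{1/2}\ge c\,\mathcal I(\nu)$.
\end{lemma}

\begin{proof}
The formula for the half-Laplacian of a power reads
\[
\Lambda r^{-1+ik}=ik\,\frac{\Gamma(1-\frac{ik}2)\Gamma(\frac12+\frac{ik}2)}{\Gamma(1+\frac{ik}2)\Gamma(\frac12-\frac{ik}2)}\,r^{-2+ik}
=ik\exp\Big(2i\sum_{n\ge1}(-1)^n\arctan\frac kn\Big)r^{-2+ik}.
\]
We have $-r^2\phi'=\nu-\dot\nu$ and $\arctan(k/n)=\int_0^\infty e^{-nx}x^{-1}\sin kx\,dx$. Plancherel's identity in $t$ gives
\[
-\langle\phi,r^2\phi'\rangle_{1/2}=\int_\RR k\sqrt{1+k^2}\,\sin\delta(k)\,|\hat\nu(k)|^2dk,\qquad
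\delta(k)=\int_0^\infty\frac{e^{-x}\tanh(x/2)}x\,\sin kx\,dx .
\]
The factor in front of $\sin kx$ decreases strictly from $1/2$ to $0$, and its integral is less than $1/2$. So $0<\delta(k)<1/2$ for $k>0$, with $\delta(k)\sim ck$ at zero and $\delta(k)\sim1/(2k)$ at infinity. The multiplier is thus comparable to $k^2/(1+|k|)$, and so is the multiplier of $\mathcal I$.
\end{proof}

\subsection{Radial Dirac operators}\label{s:rad}

Let $\phi\in\oH^{1/2}$ be radial. In polar coordinates $(r,\varphi)$, channel $j$ consists of the spinors
\[
(4\pi r)^{-1/2}\big((\psi_1+\psi_2)e^{i(j-\frac12)\varphi},\ (\psi_1-\psi_2)e^{i(j+\frac12)\varphi}\big),\qquad\psi\in L^2((0,\infty),dr;\mathbb C^2).
\]
There $D-\phi$ acts by $H_j\psi=(-i\psi_1'+im\psi_2,\ i\psi_2'-im\psi_1)-\phi\psi$, where $m=j/r$. Changing the sign of $\psi_2$ turns $H_j$ into $H_{-j}$, so we take $j>0$ in statements about one channel. The equation $H_j\psi=i\omega\psi$ reads
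\begin{equation}\label{sys}
\psi_1'=-\zeta\psi_1+m\psi_2,\qquad\psi_2'=\zeta\psi_2+m\psi_1,\qquad\zeta=\omega-i\phi,
\end{equation}
and implies
\begin{equation}\label{flux}
(|\psi_2|^2-|\psi_1|^2)'=2\Re\omega\,|\psi|^2 .
\end{equation}
We write $y=\omega r$.

Solutions behave like $r^{\pm j}(1,\pm1)$ at the origin, and both endpoints are in the limit point case. For $\Re\omega>0$ let $\psi$ and $\xi$ be solutions that are square integrable near $0$ and near $\infty$, respectively, with $\xi_1\psi_2-\xi_2\psi_1=1$. The kernel of $(H_j-i\omega)^{-1}$ is $i\xi(r)\psi(r')^T\sigma_1$ for $r>r'$, and $i\psi(r)\xi(r')^T\sigma_1$ for $r<r'$. The Weyl functions $a=\psi_1/\psi_2$ and $b=-\xi_2/\xi_1$ are analytic in $\omega$ and solve
\begin{equation}\label{ric}
a'=-2\zeta a+m(1-a^2),\qquad -b'=-2\zeta b+m(1-b^2).
\end{equation}
By \eqref{flux}, $|a|,|b|<1$, and they are the only solutions of these equations with values in the closed unit disk. By compactness they therefore depend continuously on $\phi$ in the topology of $L^1_{loc}(0,\infty)$. For $\phi=0$ we denote them by $a_0,b_0$. They come from the modified Bessel functions:
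\begin{equation}\label{bessel}
\begin{aligned}
\psi^0(y)&=\sqrt{\pi y/2}\,\big(I_{j-\frac12}-I_{j+\frac12},\ I_{j-\frac12}+I_{j+\frac12}\big),\\
\xi^0(y)&=\sqrt{y/2\pi}\,\big(K_{j-\frac12}+K_{j+\frac12},\ K_{j-\frac12}-K_{j+\frac12}\big).
\end{aligned}
\end{equation}

We shall use the combinations
\[
B=\frac{ab}{1+ab},\quad G=1-2B,\quad X=\frac{a+b}{1+ab},\quad \Pi=mX-2\zeta B,\quad W=\frac{b\,\partial_\omega a}{1+ab}.
\]
The trace of the resolvent kernel on the diagonal is $iG$. Differentiation using \eqref{ric} gives
\begin{equation}\label{ids}
\Pi'=m'X+2i\phi'B,\qquad G-1=m\,\partial_\omega a+W' .
\end{equation}
Since $|1+ab|^2\Im X=(1-|b|^2)\Im a+(1-|a|^2)\Im b$, we also have
\begin{equation}\label{ImX}
|\Im X|\le\frac{1-|ab|^2}{|1+ab|^2}=\Re G .
\end{equation}

\begin{lemma}\label{l:weyl}
\begin{enumerate}
\item[(i)] $|a|,|b|\le\mu:=2j/(2j+\Re y)$.
\item[(ii)] If $j=1/2$ and $0<y<1/2$, then $y|G|\le C/|\ln y|$.
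\item[(iii)] If $\Phi$ is analytic with $\Re\Phi\ge0$ in the right half-plane, then for $y_0>0$,
\begin{equation}\label{herg}
\int_0^{y_0}|\Im\Phi(y)-\Im\Phi(y_0)|\,dy\le\frac\pi2\,y_0\Re\Phi(y_0).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{ric}, $|a|$ is a subsolution of $\dot v=-2v\Re y+j(1-v^2)$, and $|b|$ is a subsolution of the same equation run backwards. Since $j\ge1/2$, we have $0\ge\dot\mu\ge-2\mu\Re y+j(1-\mu^2)$. So $\mu$ is a supersolution in both directions. Now $(|a|-\mu)_+$ is nonincreasing and vanishes at $r=0$, while $(|b|-\mu)_+$ is bounded and would grow exponentially in $r$ if it were positive anywhere. This proves (i).

In the same way $|b|\le b_0$ for real $\omega$. For $j=1/2$ we have $1-b_0\sim2y|\ln y|$ by \eqref{bessel}, which gives (ii).

By the Herglotz representation it suffices to check (iii) for $\Phi(y)=(y+i\lambda)^{-1}$ with real $\lambda\ne0$. With $\tan\theta=y_0/|\lambda|$, the left-hand side equals $\theta-\sin\theta\cos\theta\le\theta\sin^2\theta$, and $y_0\Re\Phi(y_0)=\sin^2\theta$.
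\end{proof}

We will see in Lemma \ref{l:dens} that the channel densities of a state satisfying \eqref{EL} are given by a formula of Wichmann-Kroll type \cite{WK}:
\begin{equation}\label{dens}
\rho_j=\frac1\pi\Big(\phi+\int_0^\infty\Im G\,d\omega\Big)+\lambda_j|\psi_*|^2,\qquad|\lambda_j|\le\frac12 .
\end{equation}
Here $\psi_*$ is a normalized element of $\ker H_j$, or zero if the kernel is trivial. In the rest of this section $\rho_j$ is any function of this form. We write $n_j(t)=r\rho_j(r)$, or $n_j[\phi]$ to indicate the potential.

At $\omega=0$ the function $r^j|\psi|$ is nondecreasing for every solution of \eqref{sys}. Hence $r|\psi_*|^2\le2j-1$, and there is no kernel if $j=1/2$. Using (i) for $y\ge j$ and \eqref{herg} with $y_0=j$, we obtain
\begin{equation}\label{crude}
|\pi n_j-\nu|\le Cj .
\end{equation}
For $j=1/2$ the lemma also shows that $\Im G$ is integrable in $y\in(0,\infty)$ \emph{uniformly in $r$ and $\phi$}. Thus $\pi n_{1/2}-\nu$ converges pointwise whenever $a$ and $b$ do.

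\subsection{Estimates for the channel densities}

The first estimate separates the linear response and controls large angular momenta.

\begin{lemma}\label{l:lin}
Let $A=\|\nu\|_*<\infty$. Then $n_j^{(1)}=\lim_{\eps\to0}n_j[\eps\phi]/\eps$ exists, and
\begin{equation}\label{cubic}
|n_j-n_j^{(1)}|\le C\min\{j+Aj^{1/4},\ A^3j^{-5/4}\}.
\end{equation}
For every bounded interval $I$ we have $|\int_In_j^{(1)}dt|\le CA$. If $j^{3/4}\ge CA$, then also $|\int_I(n_j-n_j^{(1)})\,dt|\le CA^3j^{-9/4}$. The constants are universal.
\end{lemma}

\begin{proof}
Let $\omega\ge0$, with $a_0=b_0=1$ at $\omega=0$. We have $y+ja_0\ge cj$ and $y+jb_0\ge cj$. For $j=1/2$ this follows from \eqref{bessel}. For $j\ge3/2$ it holds because $j/(j+2y)$ is a subsolution in both directions.

Replace $\phi$ by $z\phi$ in \eqref{ric}, with $z\in\mathbb C$, and write $a=a_0+\mu v$. Then
\[
\dot v=-(2y+2ja_0+\dot\mu/\mu)v-j\mu v^2+2iz\nu(a_0/\mu+v).
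\]
Since $|\dot\mu/\mu|\le y$, the damping coefficient is at least $cj$. Moreover,
\[
\int_{-\infty}^te^{-cj(t-t')}|\nu(t')|\,dt'\le CAj^{-3/4}.
\]
Hence Duhamel's formula from $t=-\infty$ is a contraction on a small universal ball of $L^\infty(\RR)$, provided $|z|\le z_0:=c'j^{3/4}/A$ with $c'$ small. The same applies to $b$, starting from $t=+\infty$.

We obtain solutions $a_z,b_z$, analytic in $z$, with $|a_z|,|b_z|\le2\mu$ and $|1+a_zb_z|\ge1/2$. For real $z$ they are the Weyl functions of $z\phi$, because $\Re a_z>0$ near $r=0$ and $b_z\to0$ at infinity. In that case $G_z$ is bounded as $\omega\to0$, so the kernel is trivial. Also $\overline{G_z}=G_{-z}$, and therefore
\[
\pi n_j[z\phi]=z\nu+\frac1{2i}\int_0^\infty(G_z-G_{-z})\,dy .
\]
The integral is odd and analytic in $|z|<z_0$, and is bounded by $C\int\mu^2dy\le Cj$. Cauchy's estimates give $|\pi n_j^{(1)}-\nu|\le CAj^{1/4}$. With \eqref{crude}, this is the first bound in \eqref{cubic}. They also give the second bound if $z_0\ge2$. If $z_0<2$, the second bound follows from the first.

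Next, difference quotients in $\omega$ of the equation for $a_z$ solve a linear equation with the same damping. Duhamel's formula gives $|\partial_\omega a_z|\le Cr\mu/j$, so $\int_0^\infty|W_z|\,d\omega\le C$. At $\omega=0$ the bounded function $v=a_za_{-z}-1$ solves $\dot v=-j(a_z+a_{-z})v$, and hence vanishes. Integrating the second identity in \eqref{ids} over $\omega$ and using \eqref{ric}, we find
\[
2\pi i\,n_j[z\phi]=\frac d{dt}\Big(\ln a_z\big|_{\omega=0}+\int_0^\infty(W_z-W_{-z})\,d\omega\Big).
\]
The bracket is odd and analytic in $z$, and is bounded by a universal constant. Cauchy's estimates now give the integral bounds.
\end{proof}

The second estimate compares the charge in an annulus with a rotation number. For $\Re\omega\ge0$ let $\hat\psi$ be the solution of \eqref{sys} with $r^{-j}\hat\psi\to(1,1)$ as $r\to0$. By \eqref{flux}, $\hat\psi_2$ has no zeros. Put
\begin{equation}\label{rot}
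\vartheta_j(r,\omega)=-\arg\big(e^{-\omega r}\hat\psi_2\big),\qquad\vartheta_j(0,\omega)=0,
\qquad\text{so that}\quad\dot\vartheta_j=\nu-j\Im a .
\end{equation}
The function $r^{-j}\hat\psi$ solves a Volterra equation. So $\vartheta_j(1,\omega)$ is bounded when $|\omega|\le2$ and $\phi|_{(0,1)}$ ranges over a compact subset of $L^1(0,1)$.

Up to an error of at most $\pi$, the increment of $\vartheta_j$ over $[r_1,r_2]$ can be computed from \emph{any} nonzero solution with $|\psi_1|\le|\psi_2|$ at $r_1$. Indeed, $\psi_2(r_2)/\psi_2(r_1)$ is an affine function of $\psi_1(r_1)/\psi_2(r_1)$ without zeros in the closed unit disk.

\begin{lemma}\label{l:count}
For all $R\ge1$ and $\bar\vartheta\in\RR$,
\[
\Big|\pi\int_1^R\rho_j\,dr-\bar\vartheta\Big|\le C\Big(1+\sup_{|y-1|\le1/2}|\vartheta_j(R,y/R)-\bar\vartheta|\Big),
\]
where $y$ is complex. For fixed $j$, the constant is uniform when $\phi|_{(0,1)}$ ranges over a compact subset of $L^1(0,1)$.
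\end{lemma}

\begin{proof}
Denote the bracket on the right by $\mathcal R$. By \eqref{ids},
\[
\Phi(\omega):=\int_0^RG\,dr=\partial_\omega\ln\hat\psi_2(R,\omega)+W(R,\omega).
\]
There is no boundary term at the origin, since $a,b\to1$ and $\partial_\omega a\to0$ there. For $\omega>0$, the Schwarz-Pick lemma gives $|\partial_\omega a|\le(1-|a|^2)/(2\omega)$, hence $|W|\le\mu/\omega$.

The gradient estimate for the harmonic function $\vartheta_j(R,\cdot)$ now gives $|\Phi(1/R)|\le CR\,\mathcal R$. Since $\Re\Phi>0$, \eqref{herg} implies $\int_0^{1/R}|\Im\Phi|\,d\omega\le C\mathcal R$. For $\omega>1/R$ we use $\Im\Phi=-\partial_\omega\vartheta_j+\Im W$. It follows that
\[
\int_0^{\omega_1}\Im\Phi\,d\omega+\vartheta_j(R,\omega_1)=\bar\vartheta+O(\mathcal R)\qquad(\omega_1\ge1).
\]
Subtract the same relation for $R=1$ and $\bar\vartheta=0$, and let $\omega_1\to\infty$. Then $\vartheta_j(R,\omega_1)-\vartheta_j(1,\omega_1)\to\int_1^R\phi\,dr$. The last term in \eqref{dens} contributes at most $\pi/2$, and the lemma follows.
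\end{proof}

\section{Variational setting}\label{s:var}

\subsection{Duality and proof of Theorem \ref{t:ex}}

For $f\in\mathcal X$ define
\[
F(f)=\sup_{Q\in\mathcal K}\big(\langle\rho_Q,f\rangle-T(Q)\big),\qquad J(f)=F(f)+\frac1{4\pi g}\|f-V\|_{1/2}^2 .
\]
The functional $F$ is convex and nonnegative. By \eqref{rhobd} it is bounded on bounded sets, hence locally Lipschitz.

The sublevel sets of the affine functional $T$ are compact in the weak operator topology, and $Q\mapsto\langle\rho_Q,f\rangle$ is continuous on them. For $f\in C_c^\infty$ the continuity follows from \eqref{rho} and the compactness of $|D|^{-1/2}f|D|^{-1/2}$. It extends to $f\in\mathcal X$ by \eqref{rhobd}. Consequently
\[
\mathcal L(Q,f)=T(Q)-\langle\rho_Q,f\rangle-\frac1{4\pi g}\|f-V\|_{1/2}^2
\]
is affine with compact sublevel sets in $Q$, and concave in $f$. In particular, the supremum defining $F$ is attained.

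For such a function the minimax theorem \cite[Sec.~6.2]{AE} states that $\min_Q\sup_f\mathcal L=\sup_f\inf_Q\mathcal L$, and that the minimum is attained. Now $\sup_f\mathcal L(Q,f)$ equals $E(Q)$ on $\mathcal A$ and $+\infty$ elsewhere. So $E$ has a minimizer $Q$, and $E(Q)=-\inf J$. The density is unique because the Coulomb term is strictly convex. Completing the square in $J(f)\ge-\mathcal L(Q,f)$ gives
\begin{equation}\label{quad}
J(f)\ge\inf J+\frac1{4\pi g}\|f-\phi\|_{1/2}^2 .
\end{equation}
The choice $f=0$ shows that $\|\phi\|_{1/2}\le\|V\|_{1/2}$. Under \eqref{V} we have $V\in\mathcal X$, and the choice $f=V$ shows that $\phi\to V$ in $\oH^{1/2}$ as $g\to0$.

It remains to prove \eqref{EL}. Since $\phi\in L^4$, the operator $H=D-\phi$ is self-adjoint on $H^1$. Since $|D|^{1/2}Q$ is bounded, $\gamma=P_-+Q$ preserves $H^{1/2}$. Let $Y$ be a finite rank operator with range in $H^{1/2}$ such that $0\le\gamma+Y\le1$. Its density lies in $L^{4/3}$. Differentiating $E(Q+\eps Y)$ at $\eps=0^+$ gives $\Tr HY\ge0$ in the sense of forms.

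Let $P_v$ be the orthogonal projection onto a vector $v\in H^1$. The choice $Y=e^{i\eps P_v}\gamma e^{-i\eps P_v}-\gamma$, with $\eps$ of either sign, shows that $\langle Hv,\gamma v\rangle$ is real. Hence $\gamma$ commutes with $H$. The choices $Y=-\gamma P_v\gamma$ and $Y=(1-\gamma)P_v(1-\gamma)$ give $\gamma H\gamma\le0\le(1-\gamma)H(1-\gamma)$. This implies \eqref{EL} and proves Theorem \ref{t:ex}. \qed

\medskip
The same argument shows that a maximizer for $F(f)$ satisfies \eqref{EL} with $\phi=f$. If $V$ or $f$ is radial, we may and do choose the optimal state rotation invariant, by averaging. For radial $V$, averaging and density also give $\inf_{\mathcal X}J=\inf_{\mathcal C}J$.

\subsection{A representation of the density}

Let $Q\in\mathcal K$ be rotation invariant and let $f$ be radial. By \eqref{rho}, $\langle\rho_Q,f\rangle=\sum_j\langle\rho_{Q_j},f\rangle$, and the series converges absolutely.

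\begin{lemma}\label{l:dens}
If such a $Q$ satisfies \eqref{EL} with a radial $\phi\in\oH^{1/2}$, then its channel densities have the form \eqref{dens}.
\end{lemma}

\begin{proof}
We work in channel $j$. Let $f\in\mathcal C$, let $\eta_\eps$ be an even mollifier with compact support, and let $f_\eps$ be the trace class operator with kernel $f(\frac{r+r'}2)\eta_\eps(r-r')$. Then $f_\eps\to f$ strongly. The operators $f_\eps$ and $[D,f_\eps]$ are uniformly bounded, and are unchanged by multiplication with a fixed cutoff $h\in\mathcal C$.

The operator $Y=P_+f_\eps P_-$ solves $(1+|D|)Y+Y|D|=P_+(f_\eps+[D,f_\eps])P_-$. Therefore
\[
\||D|^{-1/2}Y\|_{HS}\le C\||D|^{-1/2}(1+|D|)^{-1}h\|_{HS}<\infty,
\]
and $|D|^{-1/2}Y$ converges weakly in the Hilbert-Schmidt class. Since $hQ_{\pm\pm}h$ are trace class, it follows that $\Tr f_\eps Q_j\to\langle\rho_{Q_j},f\rangle$.

By \eqref{EL}, the block of $\gamma$ in this channel is $\frac12(1-\sgn H_j)+\lambda_j|\psi_*\rangle\langle\psi_*|$, and $\sgn H_j=\frac2\pi\int_0^\infty\Re(H_j-i\omega)^{-1}d\omega$. Apart from the term with $\psi_*$, we thus have
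\[
\Tr f_\eps Q_j=\frac2\pi\int_0^\infty\!d\omega\iint_{r>r'}f_\eps(r,r')\,\Im\big(\xi_1(r)\psi_2(r')+\xi_2(r)\psi_1(r')\big)\,dr\,dr'.
\]
The free resolvent does not contribute, since \eqref{bessel} is real. The expression in parentheses is continuous and equals $G$ on the diagonal.

On $0<\omega<1$ we may let $\eps\to0$ by dominated convergence. Indeed, $h(H_j-i)^{-1}$ is Hilbert-Schmidt, and \eqref{herg} gives
\[
\int_0^1\big|\Re(H_j-i\omega)^{-1}-\Re(H_j-i)^{-1}\big|\,d\omega\le\frac\pi2(1+H_j^2)^{-1}.
\]
For $\omega\ge1$, put $\Delta=r-r'$ and $\Theta=\int_{r'}^r\phi$. By \eqref{sys},
\begin{equation}\label{prod}
\xi_1(r)\psi_2(r')=e^{-\omega\Delta+i\Theta}\mathsf A,\qquad
\mathsf A=\frac{\exp(-\int_{r'}^rmb)}{(1+ab)(r')}=\frac{\exp(-\int_{r'}^rma)}{(1+ab)(r)} .
\end{equation}
By Lemma \ref{l:weyl}(i), the expression in parentheses is therefore $e^{-\omega\Delta+i\Theta}+O(\omega^{-2})$. Dominated convergence applies to the remainder. The first term gives $e^{-\Delta}\Delta^{-1}\sin\Theta$, which tends to $\phi$ in $L^1_{loc}$ as $\Delta\to0$. This proves \eqref{dens}.
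\end{proof}

The linear parts of the channel densities add up to the familiar static polarizability.

\begin{lemma}\label{l:rpa}
Let $\phi\in\oH^{1/2}$ be radial with $\|\nu\|_*<\infty$. Then $\sum_{j\in\ZZ+1/2}\int n_j^{(1)}f\,dt=\frac1{16}\langle\phi,f\rangle_{1/2}$ for all $f\in\mathcal C$.
\end{lemma}

\begin{proof}
Let $Y_f$ have the momentum space kernel $(P_+fP_-)(p,p')(|p|+|p'|)^{-1/2}$. In elliptic coordinates,
\[
\int\frac{1-\cos\angle(p,p+k)}{|p|+|p+k|}\frac{d^2p}{(2\pi)^2}=\frac{|k|}{8\pi^2}\int_0^\infty\frac{du}{\cosh u}\int_0^{2\pi}\sin^2v\,dv=\frac{|k|}{16}.
\]
So $2\|Y_f\|_{HS}^2=\frac1{16}\|f\|_{1/2}^2$. It suffices to show that
\begin{equation}\label{rpaj}
\int n_j^{(1)}f\,dt=2\Re\Tr_j(Y_f^*Y_\phi),
\end{equation}
where $\Tr_j$ is the trace over channel $j$.

First let $\phi\in\mathcal C$, and let $Q^\eps$ be a maximizer for $F(\eps\phi)$. By \eqref{rhobd}, $T(Q^\eps)=O(\eps^2)$. So the first term in \eqref{rho} is $O(\eps^{4/3})$, and $\eps^{-1}Q^\eps|D|^{1/2}$ is bounded in the Hilbert-Schmidt norm. The relation $[D-\eps\phi,P_-+Q^\eps]=0$ identifies the weak limit of the kernel of $\eps^{-1}P_+Q^\eps P_-$ as $(P_+\phi P_-)(p,p')/(|p|+|p'|)$. With Lemma \ref{l:dens}, this gives \eqref{rpaj}.

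A general $\phi$ is a limit in $\oH^{1/2}$ of elements of $\mathcal C$ with bounded $\|\nu\|_*$, obtained by cutting off and mollifying in $t$. For small fixed $\eps$, $n_j[\eps\phi]$ converges locally along this sequence, because $|G-1|\le C\mu^2$ by the proof of Lemma \ref{l:lin}. By \eqref{cubic}, so does $n_j^{(1)}$. Both sides of \eqref{rpaj} therefore pass to the limit.
\end{proof}

\section{Proof of Theorem \ref{t:vir}}\label{s:vir}

We construct an operator $S$ on $L^2(0,\infty)$ which describes the polarized sea on a light ray. It is unitarily equivalent to the corresponding free operator $S_0$, which is an increasing function of the generator of dilations. Convexity then gives a trace inequality, and its evaluation near the diagonal is \eqref{vir}.

In this section $\operatorname{supp}\phi\subset(r_-,r_+)$, and constants may depend on $\phi$ and $j$.

\subsection{Bounds on the solutions}

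Normalize $\xi$ by $\xi=\xi^0(\omega r)$ for $r\ge r_+$. Then
\begin{equation}\label{jost}
\psi=\psi^0+c_+\xi^0\quad(r\ge r_+),\qquad
\psi=\kappa\psi^0,\quad\xi=\kappa^{-1}(\xi^0+c_-\psi^0)\quad(r\le r_-),
\end{equation}
with coefficients depending on $\omega$. Put $\tilde\psi=e^{-y}\psi$ and $\tilde\xi=e^y\xi$.

The number $1/\kappa$ is the Wronskian of $\xi$ and $\psi^0$ at $r_-$, and is continuous in $\Re\omega\ge0$. It has no zeros there. For $\Re\omega>0$ this follows from self-adjointness. For imaginary $\omega\ne0$ it follows from \eqref{flux}, since $|\xi_1|^2-|\xi_2|^2=1$ and $|\psi_1^0|=|\psi_2^0|$. At $\omega=0$ it is the non-resonance assumption.

For large $|\omega|$, integrate \eqref{sys} backwards from $r_+$. Gronwall's inequality and one integration by parts give $\tilde\xi_2=O(1/|\omega|)$ and $\tilde\xi_1=\exp(-i\int_r^\infty\phi)+O(1/|\omega|)$ on $[r_-,r_+]$. The coefficients $c_\pm$ are also given by Wronskians at $r_\pm$. We conclude that $\kappa^{\pm1}$ are bounded in $\Re\omega\ge0$, and that
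\begin{equation}\label{coef}
\begin{aligned}
&|c_\pm|\le C|\omega|^{\pm2j}&&\text{for }|\omega|\le1,\\
&|c_\pm|\le C|e^{\pm2\omega r_\pm}|,\qquad\kappa=e^{i\int_0^\infty\phi}+O(1/|\omega|)&&\text{for }|\omega|\ge1 .
\end{aligned}
\end{equation}
Together with \eqref{bessel} and Lemma \ref{l:weyl}(i), this gives for all $r>0$
\begin{equation}\label{solbd}
\begin{aligned}
&|\psi|\le C|y|^j,\qquad|\xi|\le C|y|^{-j}&&\text{for }|y|\le1,\\
&|\tilde\psi|+|\tilde\xi|\le C,\qquad|\tilde\psi_1|+|\tilde\xi_2|\le C/(1+\Re y)&&\text{for }|y|\ge1 .
\end{aligned}
\end{equation}

\subsection{The sea on a light ray}

Let $u_\omega=\tilde\psi_1(\cdot,\omega)$. Take two values $\omega,\omega'$ in the open right half-plane, and mark the corresponding solutions by superscripts. By \eqref{sys},
\[
\big(\tilde\psi_2^\omega\,\overline{\tilde\psi_2^{\omega'}}-\tilde\psi_1^\omega\,\overline{\tilde\psi_1^{\omega'}}\big)'=2(\omega+\overline{\omega'})\,u_\omega\overline{u_{\omega'}} .
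\]
The bracket tends to $0$ at the origin and to $1$ at infinity. So the functions $u_\omega$ have the same scalar products as the functions $e^{-2\omega r}$. Hence there is an isometry $U$ of $L^2(0,\infty)$ with $Ue^{-2\omega r}=u_\omega$.

Let $S_0$ be the compression of $\sgn(-i\partial_r)$ to the half-line. Its kernel is $\mathrm{p.v.}\ i/(\pi(r-r'))$. Define $S=US_0U^*$ and
\[
k_\omega(r,r')=e^{-\omega(r-r')}\begin{cases}\xi_1(r)\psi_2(r'),&r>r',\\ \psi_1(r)\xi_2(r'),&r<r'.\end{cases}
\]

\begin{lemma}\label{l:S}
The operator $U$ is unitary. The difference $S-S_0$ has a locally bounded kernel, and for $r\ne r'$
\begin{equation}\label{S}
S(r,r')=\frac{2i}\pi\int_0^\infty\big(k_\omega(r,r')-\overline{k_\omega(r',r)}\big)\,d\omega .
\end{equation}
If $\phi=0$, then $S=S_0$.
\end{lemma}

\begin{proof}
For imaginary $\omega\ne0$, the map $\psi\mapsto\sigma_1\bar\psi$ preserves solutions. Wronskians and \eqref{flux} give $\psi=\sigma_1\bar\xi+\mathsf s\,\xi$ with $|\mathsf s|=1$, hence $\sigma_1\bar\psi=\bar{\mathsf s}\psi$. It follows that
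\[
u_\omega(r)\overline{u_\omega(r')}=k_\omega(r,r')+\overline{k_\omega(r',r)}\qquad(\Re\omega=0).
\]

Let $h\in C_c^\infty(0,\infty)$, and put $\Phi(\omega)=\langle h,k_\omega h\rangle$ and $w(\lambda)=|\langle h,u_{-i\lambda}\rangle|^2$. By \eqref{solbd}, $\Phi$ is bounded and analytic in the right half-plane. We have just shown that $2\Re\Phi(-i\lambda)=w(\lambda)$. For $\omega>0$, \eqref{prod} and \eqref{solbd} give, locally uniformly in $r,r'$,
\begin{equation}\label{kas}
k_\omega(r,r')=\mathbf 1_{r>r'}\,e^{-2\omega\Delta}\big(1+O(\Delta)\big)+O\big((1+\omega)^{-2}\big).
\end{equation}
So $2\omega\Phi(\omega)\to\|h\|^2$ as $\omega\to+\infty$. The Poisson representation of $\Re\Phi$ now yields
\[
\Phi(\omega)=\frac1{2\pi}\int_\RR\frac{w(\lambda)\,d\lambda}{\omega+i\lambda},\qquad\frac1\pi\int_\RR w\,d\lambda=\|h\|^2 .
\]

On the other hand, $\langle h,u_\omega\rangle=\langle U^*h,e^{-2\omega r}\rangle$ for $\Re\omega>0$. Taking boundary values gives $w(\lambda)=|\widehat{U^*h}(2\lambda)|^2$. Plancherel's identity shows that $\|U^*h\|=\|h\|$, so $U$ is unitary. It also shows that
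\[
\langle h,Sh\rangle=\frac1\pi\int_\RR w\sgn\lambda\,d\lambda=-\frac4\pi\int_0^\infty\Im\Phi(\omega)\,d\omega .
\]
With \eqref{kas}, this gives \eqref{S} and the local boundedness. If $\phi=0$, then $U$ commutes with dilations. It therefore commutes with $S_0$, which is a convolution in $t$.
\end{proof}

\subsection{Expansion near the diagonal}

For $r>r'$ write $S(r,r')=i\Sigma/(\pi\Delta)$, with $\Delta$ and $\Theta$ as in \eqref{prod}. Put
\[
v=\pi\rho_j-\phi=-2\Im\int_0^\infty B\,d\omega,\qquad\Xi=m^2+2\Re\int_0^\infty(4\omega B-mX)\,d\omega .
\]

\begin{lemma}\label{l:exp}
Locally uniformly as $\Delta\to0$, with coefficients evaluated at $(r+r')/2$,
\begin{equation}\label{exp}
e^{-i\Theta}\Sigma=1+2iv\Delta+\Xi\Delta^2+o(\Delta^2).
\end{equation}
Moreover, $\int_0^\infty r\,\Xi\,dr=2\int_0^\infty(r^2\phi)'v\,dr$.
\end{lemma}

\begin{proof}
Locally in $r$, the functions $a,b$ and their first two derivatives are $O((1+\omega)^{-1})$. This follows by differentiating \eqref{ric}, which gives linear equations with damping $2\omega+O(1)$. Then \eqref{ric} gives $a,b=m/(2\omega)+O(\omega^{-2})$. Thus $B=m^2/(4\omega^2)+O(\omega^{-3})$ and $4\omega B-mX=O(\omega^{-2})$. Also $(1+ab)^{-1}=\xi_1\psi_2$ is bounded, by \eqref{solbd}.

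By \eqref{S} and \eqref{prod},
\[
e^{-i\Theta}\Sigma=2\Delta\int_0^\infty e^{-2\omega\Delta}\mathsf A\,d\omega+2\Delta e^{-2i\Theta}\int_0^\infty\overline{\mathsf A\,b(r)a(r')}\,d\omega .
\]
We expand about the midpoint, using the geometric mean of the two expressions for $\mathsf A$ and the identity $ab'-a'b=4\zeta ab-m(a+b)(1-ab)$:
\begin{align*}
\mathsf A&=1-B-\tfrac\Delta2mX+O\big(\Delta^2(1+\omega)^{-2}+\Delta^3(1+\omega)^{-1}\big),\\
\mathsf A\,b(r)a(r')&=B+\tfrac\Delta2(4\zeta B-mX)+O\big(\Delta^2(1+\omega)^{-2}\big).
\end{align*}
The errors contribute $O(\Delta^3)$. Up to these, the first term of $e^{-i\Theta}\Sigma$ equals
\[
1-2\Delta\!\int\! B\,d\omega+\Delta^2\!\int\! e^{-2\omega\Delta}(4\omega B-mX)\,d\omega+2\Delta\!\int\!\big(1-(1+2\omega\Delta)e^{-2\omega\Delta}\big)B\,d\omega .
\]
The last summand is $m^2\Delta^2+o(\Delta^2)$, because $\int_0^\infty x^{-2}(1-(1+x)e^{-x})\,dx=1$. In the second term of $e^{-i\Theta}\Sigma$, the contributions of $\phi$ from $\Theta$ and from $\zeta$ cancel. What remains is
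\[
2\Delta\int\bar B\,d\omega+\Delta^2\int\overline{(4\omega B-mX)}\,d\omega+O(\Delta^3).
\]
Adding the two terms proves \eqref{exp}.

By \eqref{ids}, $r(4\omega B-mX)=2i(r^2\phi)'B-(r^2\Pi)'$. For $\phi=0$ we have $\Sigma=1$ by Lemma \ref{l:S}, so $\Xi=0$. Subtracting this case, whose $\Pi$ we call $\Pi_0$, gives
\[
r\,\Xi=2(r^2\phi)'v-2\Big(r^2\Re\int_0^\infty(\Pi-\Pi_0)\,d\omega\Big)'.
\]
Now $B=-\psi_1\xi_2$ and $X=\xi_1\psi_1-\xi_2\psi_2$. So $|\Pi-\Pi_0|$ is at most $C(m+\omega)|c_+||\xi^0|^2$ for $r>r_+$, and at most $C(m+\omega)|c_-||\psi^0|^2$ for $r<r_-$. By \eqref{coef}, the bracket is $O(r^{-2j})$ at infinity and $O(r)$ at zero. This proves the last assertion.
\end{proof}

\subsection{The trace inequality}

We pass to the variable $t$, which multiplies kernels by $\sqrt{rr'}$. Then $S_0$ is the convolution with $i/(2\pi\sinh(\tau/2))$, that is, $S_0=\tanh\pi K$ with $K=-i\partial_t$. Choose a real function $\theta$ with $\theta'=\phi+2v$, and put
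\[
\tilde S=e^{-i\theta}Se^{i\theta},\qquad Y=\tilde S-S_0,\qquad d(\tau)=\int_\RR Y(t+\tfrac\tau2,t-\tfrac\tau2)\,dt .
\]

\emph{Step 1: the kernel of $Y$.} By \eqref{S} and \eqref{solbd}, $|S(t,t')|\le Ce^{-|t-t'|/2}$ for $|t-t'|\ge1$. By \eqref{jost}, $k_\omega$ differs from its free value by
\[
c_+e^{-\omega(r-r')}\xi_1^0(\omega r)\xi_2^0(\omega r')\quad(r,r'>r_+),\qquad
c_-e^{-\omega(r-r')}\psi_1^0(\omega r)\psi_2^0(\omega r')\quad(r,r'<r_-).
\]
Hence, by \eqref{coef}, the kernel of $S-S_0$ is smooth where $r,r'>2r_+$ or $r,r'<r_-/2$. There it is real on the diagonal, and it is $O(e^{-|t|+C|t-t'|})$ together with its first derivatives.

In these regions, for $0<\tau=t-t'<1$, we therefore have $\Re\Sigma-1=O(\tau^2e^{-|t|})$ and $\Im\Sigma=O(\tau e^{-|t|})$. By \eqref{exp}, $\dot\theta=O(e^{-|t|})$. Combining these bounds with the local boundedness in Lemma \ref{l:S}, we get
\begin{equation}\label{Ybd}
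|Y(t,t')|\le Ce^{-c(|t|+|t'|)} .
\end{equation}
By \eqref{exp} and the choice of $\theta$,
\[
\Re\big(e^{-i\theta(r)+i\theta(r')}\Sigma\big)=1+(\Xi+2v^2)\Delta^2+o(\Delta^2).
\]
The preceding bounds justify dominated convergence in $t$, and give
\begin{equation}\label{dlim}
\lim_{\tau\downarrow0}\frac{\Im d(\tau)}\tau=\frac1\pi\int_0^\infty r(\Xi+2v^2)\,dr .
\end{equation}

\emph{Step 2: $\Tr(p(\tilde S)-p(S_0))=0$ for every even polynomial $p$.} Let $L$, $M$ and $M_0$ be the operators from $L^2((0,\infty),d\omega)$ to $L^2((0,\infty),dr)$ whose kernels are $e^{-2\omega r}$, $u_\omega(r)$ and the free $u_\omega(r)$. Then $M=UL$ and $LL^*=\pi/(2\cosh\pi K)$. Let $\tilde M=e^{-i\theta}Me^{i\theta_1}$, where $\theta_1(\omega)$ is smooth, real, and constant near $0$ and near $\infty$. By Lemma \ref{l:S},
\begin{equation}\label{SM}
1-\tilde S^2=\big(\tfrac2\pi\tilde M\tilde M^*\big)^2,\qquad1-S_0^2=\big(\tfrac2\pi M_0M_0^*\big)^2 .
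\end{equation}

In the variables $(t,\ln\omega)$, the kernels of $M$ and $M_0$ are $O(e^{-|\ln y|/2})$ by \eqref{solbd}. Choose $\theta_1(0)=\theta(\infty)$ and $\theta_1(\infty)=\theta(0)-\int_0^\infty\phi$, where $\theta$ is regarded as a function of $r$. Then \eqref{jost} and \eqref{coef} show that the kernel of $\tilde M-M_0$ is $O(e^{-c|t|})$ where $|\ln y|\le c'|t|$, if $c'$ is small. So this kernel decays exponentially in both variables. The same holds for its derivative in $\ln\omega$, by Cauchy's estimates, because our bounds on $u_\omega$ hold in the sector $|\arg\omega|\le\pi/4$. Hence $\tilde M-M_0$ is a product of two Hilbert-Schmidt operators, and is trace class.

Expanding in $\tilde M-M_0$ and using cyclicity of the trace, we get for $n\ge1$
\[
\Tr\big[(\tilde M\tilde M^*)^n-(M_0M_0^*)^n\big]=\Tr\big[e^{-i\theta_1}(L^*L)^ne^{i\theta_1}-(L^*L)^n\big]=0 .
\]
The last equality holds because this trace class operator has a continuous kernel that vanishes on the diagonal. By \eqref{SM}, $p(\tilde S)-p(S_0)$ is trace class with zero trace.

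\emph{Step 3: convexity.} Let $p$ be even and convex on $[-1,1]$. For $0\le\eps\le1$ the spectral measure $\mathsf E$ of $S_0+\eps Y$ is supported in $[-1,1]$. Since $Y$ is Hilbert-Schmidt, $\partial_\eps^2p(S_0+\eps Y)$ is trace class. Its trace is
\[
\iint\frac{p'(x)-p'(x')}{x-x'}\,\Tr\big(\mathsf E(dx)\,Y\,\mathsf E(dx')\,Y\big)\ge0 .
\]
By Taylor's formula and Step 2, $\partial_\eps p(S_0+\eps Y)|_{\eps=0}$ is trace class with nonpositive trace. By \eqref{Ybd}, its kernel in the Fourier variable is continuous. So
\[
\int_\RR p'(\tanh\pi k)\,\hat d(k)\,dk\le0,
\]
and the integral converges absolutely. The choice $p(x)=x^2$ shows that the real continuous function $\hat d$ is integrable.

Every odd nondecreasing continuous function on $[-1,1]$ is a uniform limit of such $p'$, for instance of its Bernstein polynomials. We may therefore replace $p'(\tanh\pi k)$ by $\arctan\eps k=\int_0^\infty e^{-\tau/\eps}\tau^{-1}\sin k\tau\,d\tau$. This yields
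\[
\int_0^\infty e^{-\tau/\eps}\,\frac{\Im d(\tau)}\tau\,d\tau\le0\qquad(\eps>0).
\]
Dividing by $\eps$ and letting $\eps\to0$ shows that the limit in \eqref{dlim} is nonpositive. By Lemma \ref{l:exp}, $\int_0^\infty((r^2\phi)'v+rv^2)\,dr\le0$. Finally,
\[
(r^2\phi)'v+rv^2=\pi r^2\phi'\rho_j+\pi^2r\rho_j^2-\tfrac12(r^2\phi^2)',
\]
and \eqref{vir} follows. \qed

\section{Proof of Theorems \ref{t:main} and \ref{t:rg}}\label{s:main}

From now on $V$ satisfies \eqref{V} and $\phi$ is the self-consistent potential, so that $\nu(t)=\beff(e^t)$. Constants depend on $V$ but not on $g$.

\subsection{A priori estimates}

\begin{lemma}\label{l:diss}
We have $\mathcal I(\nu)+g\int_\RR n_{1/2}^2\,dt\le C$.
\end{lemma}

\begin{proof}
For $f\in\mathcal C$ and $\tau\ge0$ define $f^\tau\in\mathcal C$ by $f^\tau(r)=f(r/(1-\tau r))$ for $\tau r<1$, and by zero otherwise. Then $\partial_\tau f^\tau=r^2\partial_rf^\tau$.

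For fixed $\tau$ and $j$, the values of $\lambda$ for which $\lambda f^\tau$ is resonant are zeros of an entire function that does not vanish at $\lambda=0$. By Fubini's theorem, we may multiply $f$ by a number arbitrarily close to one so that, for almost every $\tau$, the potential $f^\tau$ is non-resonant in all channels.

The function $\tau\mapsto F(f^\tau)$ is locally Lipschitz. At a point of differentiability, write $h=f^\tau$ and let $Q$ be a maximizer for $F(h)$. Since $\rho_Q$ is a subgradient of $F$ at $h$, the derivative equals $\langle\rho_Q,r^2h'\rangle$. We sum \eqref{vir} over the channels and keep only $j=1/2$ on the right. Also, by \eqref{V},
\[
|\langle V,r^2h'\rangle_{1/2}|=\Big|\int_{\RR^2}\big(3r\Lambda V+r^2(\Lambda V)'\big)h\,d^2x\Big|\le C\|h\|_{L^4}.
\]
With Lemma \ref{l:mellin} we obtain, for almost every $\tau$,
\begin{equation}\label{dJ}
\frac d{d\tau}J(f^\tau)\le-\pi\int n_{1/2}[h]^2\,dt-\frac cg\,\mathcal I(rh)+\frac Cg\|h\|_{1/2}.
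\end{equation}

Choose such an $f$ with $J(f)<\inf J+1/k$. Since $J\ge0$, the set of $\tau$ at which \eqref{dJ} holds and the derivative is at least $-1/k$ is not empty. The function $J(f^\tau)$ decreases up to the infimum of this set. A point of the set close to its infimum gives $h_k\in\mathcal C$ with $J(h_k)<\inf J+1/k$ and
\[
\pi g\int n_{1/2}[h_k]^2\,dt+c\,\mathcal I(rh_k)\le C\|h_k\|_{1/2}+g/k .
\]
By \eqref{quad}, $h_k\to\phi$ in $\oH^{1/2}$. Along a subsequence $h_k\to\phi$ almost everywhere, and then $n_{1/2}[h_k]\to n_{1/2}$ almost everywhere by the observation after \eqref{crude}. Fatou's lemma and $\|\phi\|_{1/2}\le\|V\|_{1/2}$ finish the proof.
\end{proof}

By \eqref{crude}, \eqref{poin} and Lemma \ref{l:diss},
\begin{equation}\label{nubar}
|\bar\nu(t)|\le C+C\|n_{1/2}\|_{L^2(t,t+1)} .
\end{equation}
So $A=\|\nu\|_*$ is finite. Let $\mathcal N=\sum_j(n_j-n_j^{(1)})$. Splitting the sum at $|j|=A^{4/3}$ and using \eqref{cubic} gives $|\mathcal N|\le CA^{8/3}$. By Lemmas \ref{l:dens} and \ref{l:rpa}, the equation $\Lambda\phi=\Lambda V-2\pi g\rho$ becomes
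\begin{equation}\label{field}
\Big(1+\frac{\pi g}8\Big)\Lambda\phi=\Lambda V-\frac{g\,\mathcal N}{|x|^2}\qquad\text{in }\mathcal D'(\RR^2\setminus\{0\}).
\end{equation}
In particular, for $t_1<t_2$,
\begin{equation}\label{gauss}
\Big(1+\frac{\pi g}8\Big)\big(\bar\nu(t_2)-\bar\nu(t_1)\big)=\int_\RR(r^2\Lambda V-g\mathcal N)\big(\chi(e^{-t_2}r)-\chi(e^{-t_1}r)\big)\,dt .
\end{equation}
The last factor takes values in $[0,1]$ and has integral $t_2-t_1$.

\begin{lemma}\label{l:hold}
The function $\nu$ is bounded in $C^{1/2}(\RR)\cap L^\infty(\RR)$, uniformly in $g$.
\end{lemma}

\begin{proof}
By \eqref{gauss}, $|\bar\nu(t_2)-\bar\nu(t_1)|\le C+CgA^{8/3}|t_2-t_1|$. If $A$ is large, then $\sup|\bar\nu|>A/2$ by \eqref{poin}. So $|\bar\nu|\ge A/4$ on an interval of length $cA^{-5/3}/g$. By \eqref{nubar}, $g\int n_{1/2}^2\,dt\ge cA^{1/3}$. Lemma \ref{l:diss} now gives $A\le C$.

The functions $\phi_R(x)=R\phi(Rx)$ are therefore bounded in $L^1(\RR^2,(1+|x|)^{-3}d^2x)$. By \eqref{field}, $\Lambda\phi_R$ is bounded on $\{1/4<|x|<4\}$. Both bounds are uniform in $R$ and $g$. By interior regularity for the half-Laplacian, they control the $C^{1/2}$ norm of $\phi_R$ on $\{1/2\le|x|\le2\}$. To see this, subtract the Riesz potential of the restriction of $\Lambda\phi_R$ to the larger annulus, and apply the kernel estimate for half-harmonic functions in \cite[Sec.~4.3]{LMM} to the remainder.
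\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

Let $R_k\to\infty$. By Lemma \ref{l:hold}, a subsequence of $\nu(\cdot+\ln R_k)$ converges locally uniformly. Since $\mathcal I(\nu)<\infty$, the limit is a constant $\nu_*$, and $\nu_*=\lim\beff(R_k)$. Thus $\phi_{R_k}\to\nu_*/|x|$, with the bound $|\phi_{R_k}|\le C/|x|$. It follows that
\[
2\pi gR_k^2\rho(R_k\cdot)=R_k^2(\Lambda V)(R_k\cdot)-\Lambda\phi_{R_k}\to2\pi(\beta-\nu_*)\delta\qquad\text{in }\mathcal D'(\RR^2).
\]
This proves \eqref{coul}. It remains to show that $|\nu_*|\le1/2$.

Take $j=1/2$. Along a further subsequence, $a(R_kr,\omega/R_k)$ and $b(R_kr,\omega/R_k)$ converge locally uniformly. We use the notation of Sec.~\ref{s:rad} for the limits. They are analytic in $\omega$, are bounded by $\mu$, and solve \eqref{ric} with the potential $\nu_*/r$. Since $n_{1/2}\in L^2(\RR)$, its translates tend to zero in $L^2_{loc}$. The uniform integrability noted after \eqref{crude} gives
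\begin{equation}\label{zero}
\nu_*+\int_0^\infty\Im G\,dy=0\qquad\text{for all }r>0 .
\end{equation}

Suppose that $\nu_*>j$; the case $\nu_*<-j$ follows by complex conjugation. Regard
\[
w=r\Pi=jX+(y-i\nu_*)(G-1)
\]
as a function of $(t,y)$. By \eqref{ids}, $(\partial_t+y\partial_y)w=y(G-1)$. Fix $y_0>0$ with $\frac\pi2y_0<\nu_*-j$. Since $|w|\le C/y$ for $y\ge y_0$, the function $\Psi(t)=\Im\int_{y_0}^\infty w\,dy/y$ is bounded. Using \eqref{zero}, and then \eqref{ImX} and \eqref{herg}, we compute
\begin{align*}
\frac{d\Psi}{dt}&=\Im w(y_0)+\int_{y_0}^\infty\Im G\,dy\\
&=j\Im X(y_0)-\nu_*\Re G(y_0)+\int_0^{y_0}\big(\Im G(y_0)-\Im G(y)\big)\,dy\\
&\le-\Big(\nu_*-j-\frac\pi2y_0\Big)\Re G(y_0).
\end{align*}
But $\Re G\ge(1-\mu^2)/(1+\mu^2)$, which at $y=y_0$ is a positive constant independent of $t$. So $\Psi$ is unbounded. This contradiction proves \eqref{half}. \qed

\subsection{Proof of Theorem \ref{t:rg}}

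We let $g\to0$ along a sequence. Then $\phi\to V$ in $\oH^{1/2}$, so the constants in Lemma \ref{l:count} are uniform. Replacing $V$ by $-V$ changes the sign of $\phi$, because $\sigma_3D\sigma_3=-D$. We may therefore assume $\beta\ge0$.

\emph{Step 1: reduction to finitely many channels.} Consider a limit of $\phi_R$ as $g\to0$ and $R\to\infty$. It is bounded by $C/|x|$, and by \eqref{field} its half-Laplacian is supported at the origin. The pairing of this distribution with $h(\cdot/\eps)$ stays bounded as $\eps\to0$, for every test function $h$. So it is a multiple of $\delta$, and the limit is a multiple of $1/|x|$. Hence $\nu(t)-\bar\nu(t)\to0$ as $g\to0$ and $t\to\infty$.

We use \eqref{gauss} with $t_1=0$, and note that $\bar\nu(0)\to\frac1{2\pi}\int\chi\,\Lambda V$. This gives $\nu(t)=\beta-g\int_0^t\mathcal N+o(1)$, uniformly in $t\ge s_1/g$. Choose a large $j_0>\sup|\nu|$, independent of $g$. The integral bounds of Lemma \ref{l:lin} yield
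\begin{equation}\label{red}
\nu(t)=\beta-g\sum_{|j|\le j_0}\int_0^tn_j\,dt'+o(1)\qquad\text{uniformly in }t\ge s_1/g .
\end{equation}

\emph{Step 2: bounded intervals of $s$.} Fix $s_0>\max\{s_*,s_1\}$ and $j\le j_0$. We claim that
\begin{equation}\label{adia}
\vartheta_j(e^t,\omega)=\int_0^t\Omega_j(\nu)\,dt'+o(1/g),
\end{equation}
uniformly for $0\le t\le s_0/g$, $\Re\omega\ge0$ and $|\omega|\le2e^{-t}$.

For $\omega=0$ and $\psi_2=\bar\psi_1$, the angle $\vartheta=-\arg\psi_2$ solves
\begin{equation}\label{pruf}
\dot\vartheta=\nu-j\sin2\vartheta .
\end{equation}
It changes by at most $\pi$ on any interval where $|\nu|\le j$. For constant $\nu$ with $|\nu|>j$, it advances by $\pi\sgn\nu$ in time $\pi/|\Omega_j(\nu)|$.

Split $[0,t]$ into blocks of a fixed length $\ell$, and let $\eps>0$. On all but a bounded number of blocks, $|\omega|r\le\eps$ and the oscillation of $\nu$ is at most $\eps$. By Lemmas \ref{l:diss} and \ref{l:hold}, the bound on this number is independent of $g$. Choose $\eps$ small in terms of $\ell$. By continuous dependence on the coefficients and the remark before Lemma \ref{l:count}, the increment of $\vartheta_j$ on such a block differs from $\int\Omega_j(\nu)$ by at most $3\pi$. The total error in \eqref{adia} is thus at most $3\pi t/\ell+C_\ell$. Since $\ell$ is arbitrary, the claim follows.

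By Lemma \ref{l:count}, \eqref{red} and \eqref{adia}, the bounded functions $q_g(s)=\nu(s/g)$ satisfy
\[
q_g(s)=\beta-\frac1\pi\sum_j\int_0^s\Omega_j(q_g)\,ds'+o(1),
\]
uniformly on compact subsets of $(0,s_0]$. By the Arzel\`a-Ascoli theorem and uniqueness for \eqref{RG}, $q_g\to q$ uniformly on $[s_1,s_0]$.

\emph{Step 3: the tail.} Put $t_0=s_0/g$, so that $\nu(t_0)\to q_\infty$. Fix a small $\eps>0$, and let $[t_0,t_1)$ be the maximal interval on which $|\nu-q_\infty|<\eps$. Let $t\in[t_0,t_1)$, $\Re\omega\ge0$ and $|\omega|\le2e^{-t}$. Let $\psi$ solve \eqref{sys} with $\psi=(1,1)$ at $t_0$. We claim that
\begin{equation}\label{growth}
|\psi(t')|\le Ce^{(t''-t')/4}|\psi(t'')|\qquad(t_0\le t'\le t''\le t).
\end{equation}
It suffices to prove this where $|\omega|r\le\eps$, since the rest of the interval has bounded length. There are two cases.

If $j>q_\infty$, we may assume $j\ge q_\infty+2\eps$. Then
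\[
\frac d{dt}\Re(\psi_1\bar\psi_2)\ge\big(j-|\nu-\Im y|\big)|\psi|^2\ge0,\qquad
\frac d{dt}|\psi|^2=2\Re y\,(|\psi_2|^2-|\psi_1|^2)+4j\Re(\psi_1\bar\psi_2)\ge0,
\]
so $|\psi|$ is nondecreasing. If $j=q_\infty=1/2$, the coefficient matrix of \eqref{sys} in the variable $t$ is within $2\eps$ of a fixed nilpotent matrix. In a suitable fixed norm on $\mathbb C^2$ it therefore has norm at most $1/4$. This proves \eqref{growth} in both cases.

For $a=\psi_1/\psi_2$ we have $(\psi_2^2\,\partial_\omega a)'=-2\psi_1\psi_2$. So \eqref{growth} gives $|\partial_\omega a|\le Cr$ on $[t_0,t]$. By \eqref{rot}, the rotation of this solution over $[t_0,t]$ differs from its value at $\omega=0$ by at most $C|\omega|e^t\le C$. Together with \eqref{adia} at $t_0$, this gives
\[
\vartheta_j(e^t,\omega)=\int_0^{t_0}\Omega_j(\nu)\,dt'+\vartheta^{(j)}(t)+o(1/g),
\]
where $\vartheta^{(j)}$ solves \eqref{pruf} with $\vartheta^{(j)}(t_0)=0$. For $j>q_\infty$ we have $|\vartheta^{(j)}|\le\pi$. Lemma \ref{l:count} and \eqref{red} now yield
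\begin{equation}\label{tail}
\nu(t)=q_\infty-\frac{2g}\pi\,\vartheta^{(1/2)}(t)+o(1)\qquad\text{uniformly on }[t_0,t_1).
\end{equation}

If $q_\infty<1/2$, this says that $\nu=q_\infty+o(1)$. Suppose that $q_\infty=1/2$. Since $\nu>0$, \eqref{pruf} gives $\vartheta^{(1/2)}\ge0$, so $\nu\le1/2+o(1)$. If $\nu(t)<1/2$, let $t'$ be the last time in $[t_0,t]$ at which $\nu=1/2$, or $t'=t_0$ if there is none. Then $\vartheta^{(1/2)}$ changes by at most $\pi$ on $[t',t]$. By \eqref{tail}, $\nu(t)=\nu(t')+o(1)=1/2+o(1)$.

In all cases $\nu\to q_\infty$ uniformly on $[t_0,t_1)$. Hence $t_1=\infty$ for small $g$, and the theorem follows. \qed

\end{document}
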